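\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\begin{center}
{\LARGE The super-spinorial $R$-operator and the correlation\\[2pt]
length exponent of a random-bond Ising model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The Ising ferromagnet on the square lattice with independent random bonds is
studied for a family of bond distributions derived from ortho-symplectic
Yang-Baxter relations. At super-dimension zero the coefficients of the
super-spinorial $R$-operator become moments of the bond law with density
proportional to $(\sinh 2J)^{u-1}$. We derive the corresponding Ward identity for
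quenched averages. We use it to locate the critical point and to prove that the
averaged correlation length at distance $\delta$ from this point lies between
$c\,\delta^{-1}(\log 1/\delta)^{-1/2}$ and $C\delta^{-1}(\log 1/\delta)^{2}$.
Thus $\nu=1$ at a fixed strength of disorder, as predicted by Dotsenko and Dotsenko.
\end{abstract}

\section{Introduction}

The correlation length of the planar Ising model diverges as $\delta^{-\nu}$ with
$\nu=1$, where $\delta$ is the distance from the critical temperature. The Harris
criterion \cite{Har} does not decide whether this exponent survives independent
randomness of the bonds, because the model is exactly its marginal case. A replica
renormalization group at weak disorder predicts
$\xi\sim\delta^{-1}(\log1/\delta)^{1/2}$ \cite{DD},\cite{Sha},\cite{Shl}.
Exponents varying with the disorder have also been proposed \cite{KP},\cite{Kuh}.

Much less has been proved. Chayes, Chayes, Fisher and Spencer obtained the bound
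$\nu\ge1$ for a finite-size correlation length \cite{CCFS}. Self-dual bond laws
were considered in \cite{Fis}, and critical behaviour at self-dual points was
established in \cite{CS}. Exact calculations exist for layered disorder \cite{MW},
which behaves differently. The behaviour of the pure model persists under weak
quasi-periodic modulation \cite{GM} and under random perturbations whose strength
tends to zero with the size of the system \cite{Mah},\cite{AM}. We know of no
non-degenerate law of independent bonds for which the matching bound $\nu\le1$ has
been proved.

In the present paper we prove $\nu=1$ for a one-parameter family of such laws. Its
isotropic member has couplings $\beta J_e$, where the $J_e>0$ are independent with
density proportional to $(\sinh2J)^{-1/2}$. We show that the transition is at
$\beta=1$ and that, for small $\delta=|\beta-1|$,
\begin{equation}\label{main}
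c\,\delta^{-1}(\log1/\delta)^{-1/2}\;\le\;\xi\;\le\;C\,\delta^{-1}(\log1/\delta)^{2}.
\end{equation}
The disorder is not weak: the law charges all of $(0,\infty)$ and contains no small
parameter. General bond laws are not covered.

The starting point is the super-spinorial $R$-operator of Fuksa, Isaev, Karakhanyan
and Kirschner \cite{FIKK}, which extends the orthogonal one of
\cite{SW},\cite{CDI}. They determine it from the invariance condition and one
intertwining relation, and the result depends on the algebra only through the
super-dimension $\omega$. Quenched averages in the Ising model are described by
super-spinors with $\omega=0$ \cite{GRL}. We observe that at this value the
$R$-operator is the average of an Ising bond over a positive measure. The
intertwining relation then becomes an integration by parts in the couplings, and
this can be used for estimates.

The paper is organized as follows.

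In Sect. 2 we read off the bond law from the $R$-operator and define the model.
In Sect. 3 we write the transfer matrix of a strip in Kaufman's spinor form and
bound a boundary magnetization by the value $\lambda$ of a quadratic extremal
problem.

Sect. 4 contains the main step. We construct vector fields on the space of
couplings which act on the transfer matrix only at its two ends, and we compute the
divergence of the field attached to the extremal solution. Its bulk part is bounded
below in terms of the distance from the critical line. The remaining terms cost
only a logarithm of the width.

In Sect. 5 this gives exponential decay, first in strips and then in boxes.
In Sect. 6 we deduce (\ref{main}); the precise statement is
Proposition~\ref{final}. A standard finite-size criterion is proved in the appendix.

\section{The bond distribution}

\subsection{The coefficients of the $R$-operator as moments}

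The operator of \cite[Sect. 6]{FIKK} is a series in supersymmetrized products of
two sets of super-oscillators,
\begin{equation}\label{Rop}
\check{\mathcal R}(u)=\sum_k\frac{r_k(u)}{k!}\,\varepsilon_{\vec a,\vec b}\;
c_1^{(a_1\dots a_k)}c_2^{(b_k\dots b_1)},\qquad
r_{k+2}(u)=\frac{4(u-k)}{k+2+u-\omega}\,r_k(u).
\end{equation}
For mutually anticommuting Clifford generators the same series with coefficients
$(2iw)^k$ equals $\prod_a(1+2iw\,c_1^ac_2^a)$. This is an Ising bond with
$w=\tanh J$ in each replica $a$. We therefore look for a law of $w$ with moments
$m_k=(2i)^{-k}r_k(-u)$. At $\omega=0$ the recurrence reads
\[
m_{k+2}=\frac{k+u}{k+2-u}\,m_k .
\]
For $0<u<1$, Euler's Beta integral shows that it is satisfied by the moments of
$w^{u-1}(1-w^2)^{-u}dw$ on $(0,1)$. In terms of $J$ this is the probability law
\begin{equation}\label{law}
\mu_u(dJ)=\frac{(\sinh2J)^{u-1}}{N(u)}\,dJ,\qquad J>0 ,
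\end{equation}
where the normalization $N(u)$ is a smooth function of $u$. The law has an
exponential tail. The dual coupling $J^*$, defined by $\sinh2J\,\sinh2J^*=1$, obeys
$|dJ^*|=dJ/\sinh2J$. Hence
\begin{equation}\label{dual}
J\sim\mu_u\quad\Longleftrightarrow\quad J^*\sim\mu_{1-u}.
\end{equation}
From here on we work with (\ref{law}) directly, so no replica limit enters the proofs.

\subsection{The model}

Let the variables $J_e$ on the edges of $\Z^2$ be independent, with law $\mu_u$ on
horizontal edges and $\mu_v$ on vertical edges. Their expectation is denoted by $\E$.
The spins $\sigma_x=\pm1$ have the weight
$\exp(\beta\sum_{e=xy}J_e\sigma_x\sigma_y)$. Until Sect. 6.2 we take $\beta=1$ and
vary
\[
\theta=\tfrac12(1-u-v).
\]
By (\ref{dual}) the dual model has parameters $(1-v,1-u)$, so duality reverses the
sign of $\theta$. Positive constants $c,C$ are uniform for $u,v$ in compact subsets
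of $(0,1)$. We write $|x|$ for the maximum norm and $\Lambda_L=\{x:|x|\le L\}$.

Put $\mathcal M=\E\langle\sigma_0\rangle^+$ in the infinite volume plus state and
$\mathcal G(x)=\E\langle\sigma_0\sigma_x\rangle$ in the free state. Correlations
increase with the couplings. The inequalities of Griffiths and Harris therefore give
$\mathcal G(x+y)\ge\mathcal G(x)\mathcal G(y)$. So along each axis the limit
\[
\xi_i^{-1}=-\lim_{n\to\infty}n^{-1}\log\mathcal G(ne_i)
\]
exists, and $\mathcal G(ne_i)\le e^{-n/\xi_i}$. We define $\xi=\max(\xi_1,\xi_2)$.
Reflection symmetry gives $\mathcal G(x)^2\le\mathcal G(2x_ie_i)$, whence
\begin{equation}\label{apriori}
\mathcal G(x)\le e^{-|x|/\xi}.
\end{equation}

We use the random-cluster measure $\phi_G$ of a finite graph $G$, with cluster
weight $2$ and $p_e=1-e^{-2\beta J_e}$, and the following standard facts \cite{Gri}.
\begin{itemize}
\item[(a)] $\langle\sigma_x\sigma_y\rangle_G=\phi_G(x\lr y)$. Also
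$\langle\sigma_0\rangle^+=\phi^1(0\lr\infty)$, where $\phi^1$ is the wired measure
on $\Z^2$.
\item[(b)] Increasing events are positively correlated. Their probabilities increase
when couplings are raised, edges are added or vertices are identified. Given the
states of some edges, the others follow the random-cluster measure with the induced
identifications.
\item[(c)] For planar $G$ the dual configuration follows the random-cluster measure
of the dual graph with the dual couplings.
\end{itemize}
The magnetization is concave in non-negative external fields \cite{GHS}. Regarding
the spin at a vertex $z$ as the source of a field, we get for $x\ne z$
\begin{equation}\label{ghs}
\langle\sigma_x\sigma_z\rangle_G\le\sum_{e=yz}\beta J_e\,
\langle\sigma_x\sigma_y\rangle_{G\setminus z}.
\end{equation}

\section{The transfer matrix of a strip}

\subsection{The spinor and the vector representation}

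Consider the strip $\{1,\dots,W\}\times\{-r,\dots,r\}$, $r\ge1$, with free sides and
with plus spins in the rows $\pm r$. Let $\mathsf m_{W,r}$ be the magnetization at
the site $(1,0)$.

We follow Kaufman \cite{Kau}. Put $m=2W$ and $\eta_k=(-1)^{k-1}$. In terms of Pauli
matrices acting on a row, define
\[
H_{2i-1}=\sigma^x_i,\qquad H_{2i}=\sigma^z_i\sigma^z_{i+1},\qquad
\gamma_1=\sigma_1^z,\qquad\gamma_{j+1}=H_j\gamma_j\quad(1\le j<m).
\]
Up to signs, $\gamma_{2i-1}=\sigma_1^x\cdots\sigma_{i-1}^x\sigma_i^z$ and
$\gamma_{2i}=\sigma_1^x\cdots\sigma_i^x\sigma_i^z$. Thus the $\gamma_k$ anticommute,
$\gamma_k^2=\eta_k$ and $H_j=\pm\gamma_{j+1}\gamma_j$. For $f\in\mathbb R^m$ and
$\gamma(f)=\sum f_k\gamma_k$ it follows that
\begin{equation}\label{spinvec}
e^{aH_j/2}\,\gamma(f)=\gamma(e^{aX_j}f)\,e^{aH_j/2},\qquad
X_j=E_{j,j+1}+E_{j+1,j},
\end{equation}
where $E_{ik}$ are the matrix units.

Up to a scalar the transfer matrix is $T=T_n\cdots T_1$ with $n=4r-1$. The odd
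layers $T_t$ consist of the vertical bonds between two rows. The even layers consist
of the horizontal bonds in a row, and row $0$ is the layer $t_*=2r$. Each bond $e$
contributes a factor $e^{a_eH_j/2}$ with $j=j(e)$, where
\[
\begin{array}{llll}
\text{vertical bonds:}& j\text{ odd},& a_e=2J_e^*,& u_e=1-v,\\
\text{horizontal bonds:}& j\text{ even},& a_e=2J_e,& u_e=u.
\end{array}
\]
By (\ref{dual}) the joint density of the $a_e$ is proportional to
$\prod_e(\sinh a_e)^{u_e-1}$.

Let $g_t$ be the product of the matrices $e^{a_eX_{j(e)}}$ in layer $t$, and let
$M_t=g_t\cdots g_1$, $M_0=1$. These matrices preserve the form
$\eta=\operatorname{diag}(\eta_k)$, that is, $M_t^{\top}\eta M_t=\eta$. We call
$F(t)=M_tf$, $0\le t\le n$, a \emph{solution}, and we put
\[
\|F\|^2=|F(0)|^2+|F(n)|^2=f^{\top}Bf,\qquad B=1+M_n^{\top}M_n .
\]
Vectors in $\mathbb R^m$ carry the Euclidean norm.

\medskip\noindent
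{\bf Remark.} The Yang-Baxter relation holds here as an equality of distributions.
The star-triangle transformation \cite{Bax} is the bijection of positive triples
defined by
\[
g=e^{aX_1}e^{bX_2}e^{cX_1}=e^{a'X_2}e^{b'X_1}e^{c'X_2}.
\]
The Haar measure of $SO(2,1)$ is
$dg=\sinh b\,da\,db\,dc=\sinh b'\,da'\,db'\,dc'$, and
\[
g_{13}=\sinh a\sinh b=\sinh b'\sinh c',\qquad
g_{31}=\sinh b\sinh c=\sinh a'\sinh b'.
\]
Writing $g_{13}^{u-1}g_{31}^{v-1}dg$ in both coordinate systems shows that
independent bonds with parameters $(u,u+v,v)$, $u+v<1$, go to independent bonds with
parameters $(v,u+v,u)$. Related independence properties are known for directed
polymers and for Yang-Baxter maps \cite{Sep},\cite{SU}. This remark is not used below.

\subsection{The extremal solution}

Let $e_1$ be the first basis vector of $\mathbb R^m$. Put
\begin{equation}\label{extr}
\varphi=M_{t_*}^{\top}e_1,\qquad \lambda=\lambda_r=\varphi^{\top}B^{-1}\varphi>0 .
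\end{equation}
By the Cauchy-Schwarz inequality every solution obeys
\begin{equation}\label{chr}
F_1(t_*)^2\le\lambda\,\|F\|^2 .
\end{equation}
The \emph{extremal solution} is the one with $f=B^{-1}\varphi$. For it
$F_1(t_*)=\|F\|^2=\lambda$.

\begin{proposition}\label{bounds}
Every solution obeys $|F_k(t)|\le\|F\|$ for all $k,t$. In particular $\lambda\le1$.
Moreover $\mathsf m_{W,r}^2\le4W\lambda$.
\end{proposition}

\begin{proof}
Write $T=T_{>t}T_{\le t}$ and put $T^{k,t}=T_{>t}\gamma_kT_{\le t}$. The layers have
non-negative entries both in the $\sigma^z$ basis and in the $\sigma^x$ basis. In the
first basis the entries of $T^{k,t}$ are bounded in modulus by those of
$T_{>t}ST_{\le t}$, where $S$ is a product of matrices $\sigma^x_i$. In the second
basis the entries of $T_{>t}ST_{\le t}$ are bounded in modulus by those of $T$. So
the operator norms satisfy $\|T^{k,t}\|\le\|T\|$. The anticommutation relations and
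(\ref{spinvec}) give
\[
2\eta_kF_k(t)\,T=T^{k,t}\gamma(F(0))+\gamma(F(n))\,T^{k,t}.
\]
Separating odd and even indices, we have $\|\gamma(f)\|\le\sqrt2\,|f|$. Hence
$2|F_k(t)|\le\sqrt2\,(|F(0)|+|F(n)|)\le2\|F\|$. For the extremal solution this gives
$\lambda^2\le\lambda$.

Let $|+\rangle$ be the row of plus spins, and put
\[
\Psi_k(t)=\eta_k\,\frac{\langle+|T^{k,t}|+\rangle}{\langle+|T|+\rangle}.
\]
By (\ref{spinvec}), $F(t)^{\top}\eta\Psi(t)$ is independent of $t$ for every solution
$F$. Therefore $\Psi$ is a solution, and $\Psi_1(t_*)=\mathsf m_{W,r}$. At $t=0$ and
$t=n$ the operator $\gamma_k$ replaces a plus row by another spin configuration, up
to sign. In the $\sigma^x$ basis every spin configuration has coordinates
$\pm2^{-W/2}$, and those of $|+\rangle$ are all positive. Hence
$|\Psi_k(0)|,|\Psi_k(n)|\le1$ and $\|\Psi\|^2\le4W$. Now apply (\ref{chr}).
\end{proof}

\section{The Ward identity}

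\subsection{The non-local vector fields}

The relation which fixes (\ref{Rop}) in \cite{FIKK} has a term proportional to the
spectral parameter and a term bilinear in the generators at two sites. On a chain
the bilinear terms combine into a sum with the kernel $\sgn(i-k)$, as in the
non-local Yangian charges of \cite{Lus},\cite{Ber}. This suggests the following
construction, which has the form of an infinitesimal dressing transformation
\cite{STS}.

For a symmetric $m\times m$ matrix $P$ put
\[
\pi(P)_{ik}=\sgn(i-k)\,P_{ik}\,\eta_k,\qquad P_t=M_tPM_t^{\top},
\]
with $\sgn0=0$. Define a vector field $V^P=\sum_eV_e^P\,\partial/\partial a_e$ by
\begin{equation}\label{field}
V_e^P=\eta_j\bigl((P_t)_{j,j+1}-(P_{t-1})_{j,j+1}\bigr)
\qquad\text{for $e$ in layer $t$, }j=j(e).
\end{equation}

\begin{proposition}\label{inter}
For all $t$ we have $V^PM_t=\pi(P_t)M_t-M_t\,\pi(P)$.
\end{proposition}

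\begin{proof}
The matrix $g_t$ is block diagonal, and its blocks are intervals of length one or
two. On each off-diagonal block $\sgn(i-k)$ is constant, and
$P_t\eta=g_t(P_{t-1}\eta)g_t^{-1}$. So $\pi(P_t)-g_t\pi(P_{t-1})g_t^{-1}$ is block
diagonal. Its blocks of length one vanish. On a block $\{j,j+1\}$ the matrix $\pi(P)$
equals $\eta_jP_{j,j+1}X_j$, which commutes with $g_t$. The difference is therefore
$\sum_eV^P_eX_{j(e)}$, summed over the layer. This means that
\[
V^Pg_t=\pi(P_t)g_t-g_t\pi(P_{t-1}).
\]
The Leibniz rule for $M_t$ now gives a telescoping sum.
\end{proof}

The divergence with respect to the law of the couplings is
\[
\dv V=\sum_e\Bigl(\frac{\partial V_e}{\partial a_e}+(u_e-1)\coth a_e\;V_e\Bigr).
\]
We first compute it for $P=ff^{\top}$ with a constant vector $f$. Consider a bond $e$
in layer $t$, with $j=j(e)$. Let $(x,y)$ and $(x',y')$ be the components $j,j+1$ of
$F(t-1)$ and $F(t)$, so that
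\[
x'=x\cosh a_e+y\sinh a_e,\qquad y'=x\sinh a_e+y\cosh a_e .
\]
Put
\[
n_e=\tfrac12(x^2+y^2+x'^2+y'^2),\qquad d_e=x'^2-x^2=y'^2-y^2 .
\]
(The last equality is the conservation law behind Smirnov's primitive of a squared
fermion \cite{Smi}.) Direct calculation gives
\begin{equation}\label{local}
V_e=\eta_j(x'y'-xy)=\eta_j\,n_e\tanh a_e,\qquad
\frac{\partial V_e}{\partial a_e}=\eta_j(x'^2+y'^2)=\eta_j(n_e+d_e).
\end{equation}
The bond thus contributes $\eta_j(u_en_e+d_e)$ to the divergence. The terms $d_e$
telescope, because the quadratic form
\[
Q(f)=\sum_{i,k}\sgn(i-k)\,\eta_kf_k^2=\sum_k(m+1-2k)\,\eta_kf_k^2
\]
changes by $2\eta_jd_e$ across the bond. We obtain, for constant $f$,
\begin{equation}\label{divconst}
\dv V^{ff^{\top}}=D(F)+\tfrac12Q(F(n))-\tfrac12Q(F(0)),\qquad
D(F)=\sum_e\eta_{j(e)}u_en_e .
\end{equation}

The first and the last layer are odd. Hence each square $F_k(t)^2$ enters $n_e$ for
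exactly one vertical bond and for at most one horizontal bond. These bonds have the
weights $1-v$ and $-u$ in $D$, so
\begin{equation}\label{coerc}
D(F)\ge\theta\sum_{t=0}^n|F(t)|^2 .
\end{equation}

\subsection{The field of the extremal solution}

Now let $f=B^{-1}\varphi$, which depends on the couplings. Let $V$ be the field
(\ref{field}) with $P=ff^{\top}$ at each point. Put
\[
\Gamma_t=M_tB^{-1}M_t^{\top},\qquad\text{so that}\qquad F(t_*)=\Gamma_{t_*}e_1 .
\]
Both $\Gamma_0$ and $\Gamma_n$ have the form $(1+S)^{-1}$, with $S=M_n^{\top}M_n$
and $S=(M_nM_n^{\top})^{-1}$ respectively. In both cases $S$ is positive definite and
$\eta S\eta=S^{-1}$. Thus $\eta\Gamma_t\eta=1-\Gamma_t$ at the two ends, and
\begin{equation}\label{half}
0\le\Gamma_t\le1,\qquad(\Gamma_t)_{kk}=\tfrac12\qquad(t=0,n).
\end{equation}
It follows that $\tr(\eta\Gamma_t)=\tr(\eta\Gamma_0)=0$ for every $t$.

\begin{proposition}\label{ward}
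For the extremal solution $F$ we have
\begin{equation}\label{divV}
\dv V=D(F)+2\lambda^2-\frac\lambda2-f^{\top}\eta f
-2\sum_{t=0,n}F(t)^{\top}\pi(\Gamma_t)F(t),
\end{equation}
and $\E\,\dv V=0$.
\end{proposition}

\begin{proof}
For a constant vector $x$ let $U_x=V^{fx^{\top}+xf^{\top}}$. By the chain rule,
$\dv V$ is the right hand side of (\ref{divconst}) plus the trace of the linear map
$x\mapsto U_xf$. At a given point choose a basis with $x_b^{\top}Bx_c=\delta_{bc}$.
The trace is then $\sum_bx_b^{\top}B\,U_{x_b}f$.

Put $G(t)=M_tx$ and $\pi_t=\pi\bigl(F(t)G(t)^{\top}+G(t)F(t)^{\top}\bigr)$.
Proposition \ref{inter} gives
\begin{align*}
x^{\top}U_x\varphi&=e_1^{\top}\pi_{t_*}G(t_*)-f^{\top}B\pi_0x,\\
U_xB&=M_n^{\top}(\pi_n+\pi_n^{\top})M_n-(B-1)\pi_0-\pi_0^{\top}(B-1).
\end{align*}
Since $B\,U_xf=U_x\varphi-(U_xB)f$, we find
\begin{equation}\label{three}
x^{\top}B\,U_xf=e_1^{\top}\pi_{t_*}G(t_*)+x^{\top}B\pi_0f
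-\sum_{t=0,n}F(t)^{\top}(\pi_t+\pi_t^{\top})G(t).
\end{equation}
We sum the three terms over $x=x_b$, using
\[
\sum_bG_b(t)G_b(t)^{\top}=\Gamma_t,\qquad\sum_bBx_bx_b^{\top}=1 .
\]

In the first term everything is evaluated at $t_*$, where $\Gamma_{1k}=F_k$ and
$F_1=\lambda$. Using $\tr(\eta\Gamma)=0$ and $F^{\top}\eta F=f^{\top}\eta f$, its sum is
\[
-\sum_{k>1}\eta_k(F_1\Gamma_{kk}+\Gamma_{1k}F_k)=2\lambda^2-f^{\top}\eta f .
\]
The second term gives
\[
\sum_{i,k}\sgn(i-k)\,\eta_k\,(f_i\delta_{ik}f_k+f_k^2)=Q(F(0)).
\]
In the third term each end $t=0,n$ contributes, with a minus sign,
\[
\sum_{i,k}\sgn(i-k)\,\eta_k\bigl(F_i^2\Gamma_{kk}+2F_i\Gamma_{ik}F_k
+\Gamma_{ii}F_k^2\bigr)
=\tfrac12|F|^2+2F^{\top}\pi(\Gamma)F+\tfrac12Q(F).
\]
Here we used (\ref{half}) and the identity $\sum_k\sgn(i-k)\eta_k=1$, valid for every
$i$ because $m$ is even. On adding (\ref{divconst}) all terms containing $Q$ cancel.
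Since $\|F\|^2=\lambda$, we obtain (\ref{divV}).

By Proposition \ref{bounds} all components of $F$ are bounded by $1$. So $n_e\le2$,
and $\dv V$ is a bounded function of the couplings. The coordinates
$z_e=\log\sinh a_e$ range over $\mathbb R$, and $Vz_e=\pm n_e$ by (\ref{local}). Let
$\chi$ be smooth with compact support and $\chi(0)=1$, and put
$\chi_s=\prod_e\chi(z_e/s)$. Integration by parts gives
$\E[\chi_s\dv V]=-\E[V\chi_s]=O(1/s)$. Letting $s\to\infty$ proves $\E\,\dv V=0$.
\end{proof}

The cancellation of $Q$ is essential, since its coefficients are of the order of the
width. The remaining boundary term is controlled by the classical bound on triangular
truncation \cite{KwP},
\begin{equation}\label{trunc}
\|\pi(\Gamma)\|\le\lceil\log_2m\rceil\,\|\Gamma\| .
\end{equation}
To see it, halve the index set repeatedly. The pairs $(i,k)$ separated at a given
step contribute a block diagonal matrix. Each of its blocks consists of two
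off-diagonal submatrices of $\pm\Gamma\eta$, so it has norm at most $\|\Gamma\|$.
There are $\lceil\log_2m\rceil$ steps.

We also have $|f^{\top}\eta f|\le\min(|F(0)|^2,|F(n)|^2)\le\lambda/2$. Combining
Proposition \ref{ward} with (\ref{coerc}), (\ref{half}) and (\ref{trunc}), we
conclude that
\begin{equation}\label{key}
\theta\;\E\sum_{t=0}^n|F(t)|^2\le\bigl(1+2\lceil\log_22W\rceil\bigr)\,\E\lambda .
\end{equation}

\section{The decay of correlations}

\subsection{The strip}

\begin{proposition}\label{strip}
Let $\theta>0$ and $A=(1+2\lceil\log_22W\rceil)/\theta$. Then for all $r\ge1$
\[
\E\,\mathsf m_{W,r}^2\le4WA\,e^{-(r-1)/A}.
\]
\end{proposition}

\begin{proof}
Let $F$ be the extremal solution for half-height $r$. For $1\le s\le r$ its
restriction to $2r-2s\le t\le2r+2s-1$ is a solution for the central strip of
half-height $s$. By (\ref{chr}) for that strip,
\[
|F(2r-2s)|^2+|F(2r+2s-1)|^2\ge\lambda_r^2/\lambda_s .
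\]
The times occurring here for different $s$ are distinct. Moreover
$\E(\lambda_r^2/\lambda_s)\ge(\E\lambda_r)^2/\E\lambda_s$ by the Cauchy-Schwarz
inequality. Put $S_r=\sum_{s\le r}1/\E\lambda_s$ and $S_0=0$. Then (\ref{key}) gives
\[
S_r\le\frac{A}{\E\lambda_r}=A\,(S_r-S_{r-1}).
\]
Thus $S_r\ge e^{1/A}S_{r-1}$. Since $S_1\ge1$, we get
$\E\lambda_r\le A/S_r\le Ae^{-(r-1)/A}$. The claim follows from Proposition
\ref{bounds}.
\end{proof}

\subsection{The box}

To pass from a boundary spin to spins in the bulk we use the familiar decomposition
of a cluster at its leftmost point.

\begin{proposition}\label{box}
Let $\theta>0$, $L\ge2$ and $x,y\in\Lambda_{3L}$ with $|x-y|\ge L$. Then, with free
boundary conditions,
\[
\E\langle\sigma_x\sigma_y\rangle_{\Lambda_{3L}}\le
C\,\theta^{-1/2}L^3\exp\Bigl(-\frac{c\,\theta L}{\log L}\Bigr).
\]
\end{proposition}

\begin{proof}
Exchanging the axes does not change $\theta$, so we may assume $|x_2-y_2|\ge L$. Let
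$\mathcal C$ be a connected subgraph of a graph $G$, with $k$ vertices. Closing its
edges shows that
\[
\phi_G(\mathcal C\text{ is a cluster})=2^{1-k}\prod_{e\in\mathcal C}
\frac{p_e}{1-p_e}\;\cdot\;
\phi_G(\text{all edges meeting $\mathcal C$ are closed}).
\]
By (b) the last factor can only increase if $G$ is replaced by a subgraph containing
$\mathcal C$.

For each possible cluster $\mathcal C\subset\Lambda_{3L}$ containing $x$ and $y$,
choose a leftmost vertex $z$. Then $\mathcal C$ lies in
$G_z=\{w\in\Lambda_{3L}:w_1\ge z_1\}$, and it reaches one of the rows $z_2\pm r$,
where $r=\lceil L/2\rceil$. Summing over $\mathcal C$ gives
\[
\phi_{\Lambda_{3L}}(x\lr y)\le\sum_{z\in\Lambda_{3L}}
\phi_{G_z}(z\lr\text{one of the rows }z_2\pm r).
\]
Extend $G_z$ vertically if necessary, and identify all vertices at vertical distance
at least $r$ from $z$. By (a) and (b) each summand is at most a random variable
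distributed as $\mathsf m_{W,r}$, with $W\le6L+1$. Now apply Proposition \ref{strip},
in which $A\le C\theta^{-1}\log L$.
\end{proof}

\section{The correlation length}

\subsection{The dependence on the spectral parameters}

Let $L\ge2$. In $\Lambda_{3L}$ contract $\Lambda_L$ to one vertex and the boundary
$\{|x|=3L\}$ to another. Let $Y_L$ be the correlation of the spins at these two
vertices, and let $y_L=\E Y_L$. Apply (\ref{ghs}) to each of the two vertices in turn.
The couplings taken out are independent of each other and of the remaining graph. Hence
\begin{equation}\label{yL}
y_L\le CL^2\max\bigl\{\E\langle\sigma_x\sigma_y\rangle_{\Lambda_{3L}}:\
x,y\in\Lambda_{3L},\ |x-y|\ge L\bigr\}.
\end{equation}
The following criterion is proved in the appendix.

\begin{proposition}\label{crit}
There is an absolute constant $\varepsilon_0>0$ with the following property. If
$y_L\le\varepsilon_0$ for some $L\ge2$, then $\xi\le2L$ and $\mathcal M=0$, and the
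dual model has $\mathcal M>0$.
\end{proposition}

\begin{proposition}\label{spectral}
At $\beta=1$ we have $\xi<\infty$ and $\mathcal M=0$ for $u+v<1$, and $\mathcal M>0$
for $u+v>1$. For small $\theta>0$,
\[
c\,\theta^{-1}(\log1/\theta)^{-1/2}\le\xi\le C\,\theta^{-1}(\log1/\theta)^2 .
\]
\end{proposition}

\begin{proof}
For $\theta>0$, Proposition \ref{box} and (\ref{yL}) give
\[
y_L\le C\theta^{-1/2}L^5\exp(-c\,\theta L/\log L).
\]
This tends to zero as $L\to\infty$. Proposition \ref{crit} and duality give the first
assertion. Now take $L=\lceil C_1\theta^{-1}(\log1/\theta)^2\rceil$. For small $\theta$
we have $L\le\theta^{-2}$, so $y_L\le C\theta^{cC_1/2-11}$. If $C_1$ is large, this is
below $\varepsilon_0$ for small $\theta$. The upper bound on $\xi$ follows.

The lower bound uses the change of measure of \cite{CCFS}. By Proposition \ref{crit},
$y_L>\varepsilon_0$ for all $L$ when $u+v>1$. By continuity $y_L\ge\varepsilon_0$ on
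the line $u+v=1$, in particular at $(u+\theta,v+\theta)$. For one bond,
\[
\int\Bigl(\frac{d\mu_{u+\theta}}{d\mu_u}\Bigr)^2d\mu_u
=\frac{N(u)N(u+2\theta)}{N(u+\theta)^2}\le e^{C\theta^2}.
\]
The variable $Y_L\in[0,1]$ depends on at most $CL^2$ bonds. The Cauchy-Schwarz
inequality, (\ref{yL}) and (\ref{apriori}) therefore give, at the point $(u,v)$,
\[
\varepsilon_0^2\,e^{-C\theta^2L^2}\le y_L\le CL^2e^{-L/\xi}.
\]
Hence $\xi^{-1}\le C\theta^2L+C(\log L)/L$. Choose
$L=\lceil\theta^{-1}(\log1/\theta)^{1/2}\rceil$.
\end{proof}

\subsection{The dependence on the temperature}

Multiplication by $\beta$ takes a bond out of the family (\ref{law}). We can still
compare the two deformations, because probabilities depend on a single coupling in a
very restricted way.

\begin{proposition}\label{compare}
Fix $u,v\in(0,1)$. There are constants $c,C>0$ such that the following holds for all
$\epsilon$ close to $0$, on every finite graph whose edges are labelled horizontal or
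vertical. The averaged probability of an increasing event at parameters $(u,v)$ and
$\beta=1+\epsilon$ lies between its values at $(u+c\epsilon,v+c\epsilon)$ and at
$(u+C\epsilon,v+C\epsilon)$, both with $\beta=1$.
\end{proposition}

\begin{proof}
Fix all couplings except the coupling $K$ of one edge, and let $p=1-e^{-2K}$. This edge
is open with probability
\[
\psi_\kappa(K)=\frac{\kappa p}{1-p+\kappa p},
\]
where $\kappa\in[\frac12,1]$ depends only on the other couplings. By (b) the probability
of an increasing event is $\alpha+\alpha'\psi_\kappa(K)$, with $\alpha$ and
$\alpha'\ge0$ independent of $K$. Note that $\frac12\le d\psi_\kappa/dp\le2$.

For $J\sim\mu_u$, the derivative $\partial_\beta\E\psi_\kappa(\beta J)$ is therefore
within a factor $2$ of $\E(2Je^{-2\beta J})$. The derivative
\[
\partial_u\E\psi_\kappa(J)=\operatorname{Cov}(\psi_\kappa(J),\log\sinh2J)
\]
is within a factor $2$ of $\operatorname{Cov}(1-e^{-2J},\log\sinh2J)$, as one sees by
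writing the covariances with two independent copies of $J$. Both reference quantities
are positive, continuous in the parameters and independent of $\kappa$. So for suitable
$c,C$ and all $\kappa$, the mean of $\psi_\kappa((1+\epsilon)J)$ under $\mu_u$ lies
between the means of $\psi_\kappa(J)$ under $\mu_{u+c\epsilon}$ and
$\mu_{u+C\epsilon}$. Their order is fixed by the sign of $\epsilon$. The same holds for
$v$. It remains to replace the laws of the edges one at a time.
\end{proof}

For $\beta>1$ we define $\xi(\beta)$ as the correlation length of the model with the
dual couplings $(\beta J_e)^*$. It describes the decay of the averaged correlation of
two disorder operators. By (a) and (c), the quantities $\mathcal M$, $\mathcal G(x)$ and
the dual correlation are limits of averaged probabilities of increasing or decreasing
events on finite graphs. So Proposition \ref{compare} applies to them. For $v=1-u$ the
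two comparison models have $\theta=-c\epsilon$ and $\theta=-C\epsilon$. Apply Proposition
\ref{spectral} to these models and to their duals. Monotonicity in $\beta$ extends the
qualitative statements to all $\beta\ne1$. This proves our main result.

\begin{proposition}\label{final}
Let $0<u<1$. Consider the Ising model on $\Z^2$ with couplings $\beta J_e$, where the
$J_e>0$ are independent, with density proportional to $(\sinh2J)^{u-1}$ on horizontal
edges and to $(\sinh2J)^{-u}$ on vertical edges.
\begin{enumerate}
\item For $\beta<1$ the magnetization $\mathcal M$ vanishes and the averaged spin
correlation decays exponentially. For $\beta>1$ we have $\mathcal M>0$.
\item There are $c,C,\delta_0>0$, depending only on $u$, such that for
$0<\delta=|\beta-1|<\delta_0$
\[
c\,\delta^{-1}(\log1/\delta)^{-1/2}\le\xi(\beta)\le C\,\delta^{-1}(\log1/\delta)^2 .
\]
In particular
$\displaystyle\nu=\lim_{\beta\to1}\frac{\log\xi(\beta)}{\log(1/|\beta-1|)}=1$.
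\end{enumerate}
For $u=\frac12$ the bonds are identically distributed.
\end{proposition}

\section{Discussion}

At super-dimension zero the super-spinorial $R$-operator is an average over
ferromagnetic bonds. For the resulting law the transition is sharp, it occurs at the
self-dual point, and the disorder changes the divergence of the correlation length by at
most a power of the logarithm. The predicted power $1/2$ lies between the powers $-1/2$
and $2$ obtained here. We have not determined it, and we have not determined the magnetic
exponents.

For a general smooth density $\rho$ of the variable $a_e$, formula (\ref{divV}) remains
true with $u_e$ replaced by the function $1+\tanh a_e\,(\log\rho)'(a_e)$. This function
is constant only for the laws (\ref{law}). Its constancy lets the horizontal and vertical
contributions to $D$ cancel in the bulk at the critical point, for every realization of
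the bonds. The equality $\nu=1$ for other laws is not settled by this argument.

\appendix
\section{Proof of Proposition \ref{crit}}

Put $\varepsilon_0=\frac12(8e)^{-49}$. For $z\in\Z^2$ consider the annulus
$2Lz+(\Lambda_{3L}\setminus\Lambda_L)$, and let $Y(z)$ be the corresponding translate of
$Y_L$. Given the states of the edges outside the annulus, the probability of an open
crossing is largest when both of its boundaries are wired together. Identifying two
vertices changes probabilities by at most a factor $2$. So this conditional probability
is at most $2Y(z)$.

Let $\ell>6L$ and $k=\lfloor\ell/2L\rfloor$. An open path from $0$ to distance $\ell$
visits $k$ distinct boxes $2Lz+\Lambda_L$ whose labels $z$ form a path starting at $0$,
with diagonal steps allowed. It crosses all the corresponding annuli. There are at most
$8^k$ such sequences of labels. Each contains at least $k/49$ labels at mutual distances
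at least $4$. Their annuli are disjoint, and their variables $Y(z)$ are independent. Hence
\begin{equation}\label{arm}
\E\,\phi^1(0\lr\text{distance }\ell)\le8^k(2y_L)^{k/49}\le e^{-k}.
\end{equation}
This gives $\mathcal M=0$ and $\xi\le2L$.

By (c) the wired measure of the dual model is dual to the free measure of the original
model, which also satisfies (\ref{arm}). An open circuit surrounding a box of radius
$\ell_0$ meets the positive horizontal axis at some point $\ell\ge\ell_0$, and it connects
this point to distance at least $\ell$. By (\ref{arm}) the averaged probability that such
a circuit exists is less than $1$ for large $\ell_0$. In its absence the box meets an
infinite dual cluster. By translation invariance the dual model has $\mathcal M>0$.
\hfill$\square$

\end{document}
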